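\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Ideal polyhedra and surfaces with geodesic boundary]{Convex Ideal Polyhedra and Hyperbolic Surfaces with Geodesic Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Slide the faces of a convex ideal polyhedron in $\mathbb{H}^3$ past one another along each edge, by $\tau$ times the exterior dihedral angle. I show that this gives a bijection onto the hyperbolic spheres with holes whose boundary geodesics have length $2\pi\tau$ and whose other simple closed geodesics are longer. The case $\tau=0$ is Rivin's theorem. The result extends to every genus, to unequal boundary lengths, and to every $\tau$ in the upper half-plane.
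\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the surfaces that can be built from the faces of a convex ideal polyhedron $P$ in $\mathbb{H}^3$. Doubly covered ideal polygons count as polyhedra. Surfaces are oriented, and all isometries, conformal maps and congruences preserve orientation. Glued as they lie on $P$, the faces form a sphere with $N\ge3$ cusps. Rivin \cite{R1} showed that every such sphere comes from exactly one $P$.

Now fix $\tau\ge0$. Cut $\partial P$ along its edges, and reglue the two sides of each edge $e$ with a shift of $\tau\theta_e$, where $\theta_e$ is the exterior dihedral angle. Each shift goes in the sense that increases the shear defined in Section \ref{sec-surf}. The $\theta_e$ at a vertex add up to $2\pi$, so the completion $\g_\tau(P)$ of the new surface has $N$ geodesic boundary components of length $2\pi\tau$. A component of length $0$ means a cusp. I determine which surfaces arise:

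\begin{theorem}\label{char}
\textbf{Characterization of sheared ideal polyhedra.}
Let $L\ge0$, and let $M$ be a finite-area hyperbolic surface of genus zero with $N$ geodesic boundary components, all of length $L$. Then $M$ is isometric to $\g_{L/2\pi}(P)$ for a convex ideal polyhedron $P$ if and only if every simple closed geodesic in the interior of $M$ is longer than $L$.
\end{theorem}

\begin{theorem}\label{uniq}
\textbf{Uniqueness of the polyhedron.}
In Theorem \ref{char}, the surface $M$ determines $P$ up to congruence.
\end{theorem}

For $L=0$ the length condition is empty, and these are the two main theorems of \cite{R1}. If lengths are divided by $\tau$ and $\tau\to\infty$, the condition turns into the one in Rivin's description of dihedral angles \cite{R3}: the sum of the $\theta_e$ is $2\pi$ around a vertex, and greater along other dual cycles. So the metric and angle characterizations lie at the two ends of one family.

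The parameter may also be complex. For $\im\tau>0$, shift by $\theta_e\re\tau$ and insert a flat strip of width $\theta_e\im\tau$ along each edge. Let $\g_\tau(P)$ be the resulting punctured Riemann surface. The value $\tau=i\tanh r$ will give a second extension of Rivin's theorem, which is the case $r=0$:

\begin{theorem}\label{parallel}
\textbf{Parallel surfaces.}
Fix $r\ge0$. Every Riemann sphere with $N\ge3$ punctures is conformal to the boundary of the $r$-neighborhood of a convex ideal polyhedron, unique up to congruence.
\end{theorem}

All three theorems are cases of a result in arbitrary genus. Let $S$ be a closed surface of genus $g$, and let $V\subset S$ have $N\ge1$ points. Assume $m=6g-6+2N>0$, since the sphere with three points is trivial. Fix numbers $\Theta_v>0$ for $v\in V$. For a subsurface $Y$ whose boundary misses $V$, put
\[
\kappa(Y)=\sum_{v\in V\cap Y}\Theta_v+2\pi\chi(Y\setminus V).
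\]
Let $\cP$ be one of the following spaces, with markings taken up to isotopy fixing $V$.
\begin{itemize}
\item[(S)] $g=0$ and all $\Theta_v=2\pi$: convex ideal polyhedra with vertex set $V$.
\item[(E)] $\kappa(S)=0$: flat metrics on $S$ with cone angles $\Theta_v$, up to scale.
\item[(H)] $\kappa(S)<0$: hyperbolic metrics on $S$ with cone angles $\Theta_v$.
\end{itemize}
A metric in (E) or (H) encodes a convex ideal polyhedral surface in a cusp or a Fuchsian end, whose faces correspond to the Delaunay cells \cite{Sp,Pr}. So $\g_\tau$ makes sense in all three cases (see Section \ref{sec-del}).

Write $\cT(L)$ for the Teichm\"uller space of $S\setminus V$ with boundary lengths $L=(L_v)$. Call a compact subsurface $Y\subset S$ \emph{essential} if $\partial Y$ is nonempty, misses $V$, and has no component bounding a disk with at most one point of $V$. Call $M\in\cT(\tau\Theta)$ \emph{admissible} if
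\begin{equation}\label{adm}
\ell_M(\partial Y)>\tau\kappa(Y)\qquad\text{for every essential }Y,
\end{equation}
where $\ell_M$ is total geodesic length. If all $\Theta_v=2\pi$, then $\kappa(Y)=2\pi\chi(Y)$, and only disks need to be tested.

\begin{theorem}\label{main}
\textbf{Arbitrary genus and complex shears.}
\begin{itemize}
\item[(a)] Let $\tau\ge0$. Every admissible $M\in\cT(\tau\Theta)$ equals $\g_\tau(P)$ for exactly one $P\in\cP$.
\item[(b)] In cases \textup{(S)} and \textup{(E)}, and in case \textup{(H)} with all $\Theta_v=2\pi$, the map $\g_\tau$ is a homeomorphism of $\cP$ onto the set of admissible surfaces, for every $\tau\ge0$.
\item[(c)] If $\im\tau>0$, then $\g_\tau:\cP\to\cT(0)$ is a homeomorphism.
\end{itemize}
\end{theorem}

I do not prove (b) for hyperbolic metrics with other cone angles.

Part (a) reaches every compact hyperbolic surface $M$ with nonempty geodesic boundary. Indeed, take $\tau>\ell(\partial M)/2\pi$ and $\Theta_v=L_v/\tau$. Then we are in case (H), and $\kappa(Y)\le0$ for all essential $Y$. Part (b) has the following consequence.

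\begin{corollary}\label{volume}
For every $L\ge0$, the surfaces of Theorem \ref{char} form an open cell in their Teichm\"uller space. With boundary components labelled, their moduli space has Weil--Petersson volume
\[
\Bigl(1+\frac{L^2}{4\pi^2}\Bigr)^{N-3}\operatorname{Vol}(\mathcal{M}_{0,N}).
\]
\end{corollary}

Two values of $\tau$ in Theorem \ref{main} are known, and both are used below. The case $\tau=i$ is classical uniformization \cite{Tr}. The case $\tau=0$ is due to Rivin \cite{R1}, Fillastre \cite{Fi}, and Gu, Guo, Luo, Sun and Wu \cite{G1,G2}; see also Springborn \cite{Sp} and Prosanov \cite{Pr}. Recent work on the induced metric treats surfaces of infinite type \cite{LW,LLR,Z}, convex cores \cite{DS} and locally convex surfaces \cite{LL}, all without shearing. To my knowledge the other values of $\tau$ are new.

The operation $\g_\tau$ is a complex earthquake in the sense of McMullen \cite{Mc}, along leaves that end in cusps. The surfaces of Theorem \ref{char} form the interior of the genus zero string vertex of Costello and Zwiebach \cite{CZ}. A recursion for the volumes of such sets appears in \cite{FV}.

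Rivin's proof combines Aleksandrov's invariance of domain method with a global uniqueness theorem. Here uniqueness is at first available only within one combinatorial type, so I use a variant based on degree.

\begin{theorem}\label{principle}
\textbf{Mapping principle.}
Let $I$ be an interval containing $0$, let $F(p,t)=(f_t(p),t)$ be a continuous self-map of $\R^m\times I$, and let $\Omega\subset\R^m\times I$. Suppose that:
\begin{enumerate}
\item $f_0$ is a homeomorphism.
\item $\R^m$ has a locally finite cover by closed sets, on each of which every $f_t$ is injective.
\item $\Omega$ is open and connected, and contains $\R^m\times\{0\}$.
\item The preimage under $F$ of every compact subset of $\Omega$ is compact.
\end{enumerate}
Then every $f_t$ is open, and every point of $\Omega$ has exactly one preimage.
\end{theorem}

\begin{proof}[Outline of the proof of Theorem \ref{main}]
For real $\tau$, take $f_\tau=\g_\tau$, and let $\Omega$ consist of the admissible pairs $(M,\tau)$. Conditions (2), (3) and (4) come from Theorems \ref{cell}, \ref{omega} and \ref{proper}. The necessity of \eqref{adm} rests on a twisted triangle inequality (Theorem \ref{necessary}). For $\im\tau>0$ we start from $\tau=i$ instead, and condition (2) is Theorem \ref{cellc}.
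\end{proof}

\section{Hyperbolic geometry of surfaces with holes}\label{sec-surf}

\subsection{Geometry of shears}

Let $T$ be a triangulation of $S$ with vertex set $V$ and edge set $E$. Loops, multiple edges and self-folded triangles are allowed. Sums over the edges at a vertex count a loop twice.

Let $abc$ and $acd$ be positively oriented triangles sharing the edge $e=ac$. When their vertices are placed on the Riemann sphere, put
\begin{equation}\label{cross}
Z_e=-\frac{(c-b)(a-d)}{(a-b)(c-d)}.
\end{equation}
For adjacent ideal triangles in the hyperbolic plane $Z_e$ is positive, and $\log Z_e$ is their \emph{shear}. Define a linear map $\eps$ of $\R^E$ by
\[
(\eps y)_e=(y_{bc}-y_{ab})+(y_{da}-y_{cd}).
\]
Each triangle contributes the side preceding $e$ minus the side following it, so $\eps$ is antisymmetric. If horocycles are chosen at the vertices, and $\lambda_e$ is the signed distance between them along $e$, then the shears are $\eps\lambda/2$.

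For $z\in\R^E$, let $M_T(z)$ be the surface glued from ideal triangles with shears $z$. Let $\Gamma$ be the mapping class group fixing each point of $V$. The following facts are standard \cite{Th,Fo,Pe}.

\begin{itemize}
\item[(T1)] If all the vertex sums $L_v=\sum_{e\ni v}z_e$ are nonnegative, the completion of $M_T(z)$ lies in $\cT(L)$. This gives a homeomorphism from the cone of such $z$ onto $\bigcup_L\cT(L)$.
\item[(T2)] The image of $\eps$ is the $m$-dimensional space $W$ of vectors whose vertex sums vanish.
\item[(T3)] $\Gamma$ acts properly discontinuously on $\bigcup_L\cT(L)$. Given a compact subset and a bound, only finitely many simple closed curves have length below that bound somewhere on the subset.
\item[(T4)] In these coordinates the Weil--Petersson form of $\cT(L)$ is the constant form $\omega(\eps y,\eps y')=c_0\langle y,\eps y'\rangle$ on $W$, where $c_0\neq0$ is universal.
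\end{itemize}

\subsection{Geometry of curves}

An oriented closed curve $\gamma$ is \emph{normal} if each of its arcs in a triangle joins two different sides. The corner between these sides is the \emph{pivot} of the arc. It lies on the left or on the right. The boundary of an essential subsurface can be made normal by an isotopy. A simple normal curve is peripheral exactly when all its pivots lie on one side.

Suppose $\gamma$ crosses $e=ac$ from $abc$ to $acd$, so that $a$ is on its left. Let $\zeta^-$ and $\zeta^+$ be the M\"obius coordinates with $a=\infty$, $c=0$, $\zeta^-(b)=1$ and $\zeta^+(d)=-1$. Then $\zeta^+=Z_e\zeta^-$. The coordinate $\zeta^-$ of the next crossing is $\zeta^++1$ if the pivot is $a$, and $\zeta^+/(\zeta^++1)$ if it is $c$. Hence, if $\gamma$ crosses $e_1,\dots,e_k$, its geodesic length $\ell_\gamma(z)$ is twice the logarithm of the spectral radius of
\begin{equation}\label{hol}
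H_\gamma(z)=U_kD(z_{e_k})\cdots U_1D(z_{e_1}),\qquad
D(t)=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}.
\end{equation}
Here $U_j$ is $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ for a left pivot and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ for a right pivot. For $w\in\R^E$ write $w(\gamma)=\sum_jw_{e_j}$.

\begin{lemma}\label{lengths}
If $w\ge0$, then $\ell_\gamma(z+w)\le\ell_\gamma(z)+w(\gamma)$. If $0<c\le1$, then $\ell_\gamma(cz)\ge c\,\ell_\gamma(z)$.
\end{lemma}

\begin{proof}
All the matrices are nonnegative, and $D(z_e+w_e)\le e^{w_e/2}D(z_e)$ entrywise. This proves the first claim. Next, $\tr H_\gamma(z)^n$ is a sum of exponentials of linear forms in $z$. Since $\sum a_j^c\ge(\sum a_j)^c$, we have $\tr H_\gamma(cz)^n\ge(\tr H_\gamma(z)^n)^c$. Take $n$th roots and let $n\to\infty$.
\end{proof}

The second inequality also follows from Thurston's stretch maps \cite{Th}. The next lemma is a combinatorial Gauss--Bonnet formula.

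\begin{lemma}\label{gb}
Let $Y$ be a compact subsurface with normal boundary, oriented so that $Y$ lies on the right. Assign a real number $A$ to each corner, with sum $\Theta_v$ at each $v\in V\cap Y$ and sum $\pi-\Delta_f$ in each triangle $f$. Then, summing over the pivots of $\partial Y$,
\[
\sum_{\rm right}A-\sum_{\rm left}A=\kappa(Y)+\sum_f\Delta_f .
\]
The last sum is over the triangles whose central piece, the one meeting all three sides, lies in $Y$.
\end{lemma}

\begin{proof}
The edges cut $Y$ into pieces. A piece meeting $j$ sides contributes $1-j/2$ to $\chi(Y\setminus V)$. A piece cut off at a corner contributes $A$ to $\kappa(Y)$, and is bounded by one arc with a right pivot. A piece between two parallel arcs contributes $0$, and the terms of its two arcs cancel. A central piece contributes the sum of the corners it contains, minus $\pi$. This equals $-\Delta_f$ minus the sum of the other corners, and those corners are the left pivots of its arcs.
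\end{proof}

Let $\cX$ be the space of pairs $(M,\tau)$ with $\tau\ge0$ and $M\in\cT(\tau\Theta)$. By (T1) it is homeomorphic to $\R^m\times[0,\infty)$, with $\tau$ as the second coordinate. Define the $\Gamma$-invariant function
\[
\mu(M,\tau)=\inf_{Y\text{ essential}}\bigl(\ell_M(\partial Y)-\tau\kappa(Y)\bigr).
\]

\begin{theorem}\label{omega}
The function $\mu$ is continuous, and the set $\Omega$ of admissible pairs is $\{\mu>0\}$. It is open and connected, and contains all pairs with $\tau=0$.
\end{theorem}

\begin{proof}
We have $\kappa(Y)\le\sum_v\Theta_v$. So by (T3) the infimum is locally a minimum over finitely many $Y$. This gives everything except connectedness. If $(z,\tau)$ is admissible, in the shear coordinates of a fixed triangulation, then Lemma \ref{lengths} shows that $(cz,c\tau)$ is admissible for $0<c\le1$. This segment ends at the admissible pair $(0,0)$.
\end{proof}

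\section{Geometry of Delaunay tessellations}\label{sec-del}

Each $P\in\cP$ has a Delaunay tessellation with vertex set $V$. Its cells are inscribed in immersed round disks that contain no vertex in their interior. In case (S) the cells are the faces of $P$. Let $\cP_T$ be the set of $P$ whose tessellation is refined by $T$. The sets $\cP_T$ form a locally finite closed cover of $\cP$, with finitely many $\Gamma$-orbits \cite{R1,G1,G2}. For $P\in\cP_T$ the cross-ratio \eqref{cross} has the form
\[
Z_e=e^{s_e+i\theta_e},\qquad 0\le\theta_e\le\pi,
\]
with $s$ and $\theta$ continuous on $\cP_T$. In case (H) it is computed in the Poincar\'e disk.

We have $s=\eps\log x$, where $x_e$ is the length $|e|$ in case (E), and $\sinh(|e|/2)$ in case (H). In case (S), take $x_{ab}=|a-b|$ in any affine chart, with $x_e=1$ if $e$ ends at $\infty$. A change of chart multiplies $x_{ab}$ by a factor of the form $c_ac_b$.

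In cases (E) and (H), let $\varphi_{e,f}\in(-\pi/2,\pi/2)$ be the angle at an endpoint of $e$ between $e$ and the radius of the circumcircle of the triangle $f$. It is positive when the center is on the same side of $e$ as $f$. Number the sides of $f$ by $1,2,3$, and let $A_k$ be the angle opposite side $k$. Then
\begin{equation}\label{phi}
\theta_e=\varphi_{e,f}+\varphi_{e,f'},\qquad A_3=\varphi_1+\varphi_2,
\end{equation}
where $f'$ is the other triangle at $e$. In case (E), $\varphi_k=\pi/2-A_k$. In case (H), let $R$ be the circumradius, and let $2\beta_k$ be the central angles, with $\sum\beta_k=\pi$. Right triangle trigonometry gives
\begin{equation}\label{trig}
x_k=\sinh R\,\sin\beta_k,\qquad \sin\varphi_k=\frac{\cos\beta_k}{\sqrt{1+x_k^2}}.
\end{equation}
In particular the $x_k$ satisfy the triangle inequalities.

In all cases the vertex sums of $s$ are $0$ and those of $\theta$ are $\Theta_v$. For $\tau\ge0$ define
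\[
\g_\tau(P)=\text{the completion of }M_T(s+\tau\theta)\in\cT(\tau\Theta).
\]
Diagonals of Delaunay cells have $\theta_e=0$, so this does not depend on $T$. The map $F(P,\tau)=(\g_\tau(P),\tau)$ is $\Gamma$-equivariant. It is continuous on each $\cP_T\times[0,\infty)$, and hence everywhere.

I use the following known results.

\begin{theorem}[\cite{R1,G1,G2,Sp}; \cite{Tr}]\label{known}
In each of the three cases, $\g_0:\cP\to\cT(0)$ is a homeomorphism. So is the map taking $P$ to the conformal structure on the complement of $V$, in the Riemann sphere or in the cone surface.
\end{theorem}

\subsection{Lengths of closed geodesics}

Split each $z_e=s_e+\tau\theta_e$ between its two triangles. The share of $f$ is $\log(x_{\rm preceding}/x_{\rm following})+\tau\varphi_{e,f}$. Consider an arc of $\gamma$ that enters $f$ by side $1$ and leaves by side $2$. Write $z_1,z_2$ for the shares of $f$ on these sides, and $A=\varphi_1+\varphi_2$. Up to conjugation, \eqref{hol} is the product over all arcs of the matrices $\sqrt{x_2/x_1}\,D(z_2)UD(z_1)$, since the scalar factors cancel around $\gamma$. For left and right pivots these matrices are
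\begin{equation}\label{transfer}
\begin{aligned}
Q_l&=e^{-\tau A/2}\begin{pmatrix}\frac{x_2}{x_1}e^{\tau A}&\frac{x_3}{x_1}e^{\tau\varphi_2}\\[2pt]0&1\end{pmatrix},\\
Q_r&=e^{\tau A/2}\begin{pmatrix}1&0\\[2pt]\frac{x_3}{x_1}e^{-\tau\varphi_2}&\frac{x_2}{x_1}e^{-\tau A}\end{pmatrix}.
\end{aligned}
\end{equation}
This computation uses only $s=\eps\log x$ and $\theta_e=\varphi_{e,f}+\varphi_{e,f'}$.

\begin{lemma}\label{twist}
\textbf{Twisted triangle inequality.}
In a Euclidean triangle with sides $x_k$ and opposite angles $A_k$,
\[
x_2e^{\sigma A_3}+x_3e^{-\sigma A_2}\ge x_1\qquad\text{for all real }\sigma.
\]
\end{lemma}

\begin{proof}
For $0\le t\le\pi$,
\[
e^{\sigma t}-\cos t-\sigma\sin t=(1+\sigma^2)\int_0^te^{\sigma r}\sin(t-r)\,dr\ge0.
\]
Now use $x_2\cos A_3+x_3\cos A_2=x_1$ and $x_2\sin A_3=x_3\sin A_2$.
\end{proof}

The next theorem plays the part of Rivin's inequality for cutsets \cite{R1}.

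\begin{theorem}\label{necessary}
In the cases listed in Theorem \ref{main}(b), $\ell_{\g_\tau(P)}(\partial Y)\ge\tau\kappa(Y)$ for every $P\in\cP$, every $\tau\ge0$ and every essential $Y$.
\end{theorem}

\begin{proof}
Make $\partial Y$ normal, with $Y$ on its right.

\emph{Case} (E). Let $u$ be the column vector $(e^{\tau\pi/2},1)$. Since $\varphi_2=\pi/2-A_2$, Lemma \ref{twist} with $\sigma=\pm\tau$ gives the entrywise inequalities
\begin{equation}\label{sub}
Q_lu\ge e^{-\tau A/2}u,\qquad Q_ru\ge e^{\tau A/2}u.
\end{equation}
If a nonnegative matrix $H$ satisfies $Hu\ge cu$ for a nonzero vector $u\ge0$, its spectral radius is at least $c$. So each component of $\partial Y$ has length at least $\tau(\sum_{\rm right}A-\sum_{\rm left}A)$. Add over the components and apply Lemma \ref{gb}.

In the remaining cases we may assume that $Y$ is a disk.

\emph{Case} (H). Lift $Y$ and $T$ to the Poincar\'e disk. Replace each triangle by the Euclidean triangle with the same vertices. It is inscribed in the same circle and is positively oriented. The cross-ratios do not change, so neither do $s$ and $\theta$. By \eqref{phi} the new angles still have sum $2\pi$ at each vertex. The argument of case (E) now applies.

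\emph{Case} (S). By continuity, assume that no four vertices are concyclic. Send a vertex outside $Y$ to $\infty$. The triangles that avoid $\infty$ are positively oriented Euclidean triangles, and we define $\varphi$ on them as in case (E). In a triangle with a vertex at $\infty$, put $\varphi=\pi/2$ on the finite side and $\varphi=\theta_e/2$ on each infinite side $e$. By \eqref{cross}, $\theta_e=\varphi_{e,f}+\varphi_{e,f'}$ on all edges, so \eqref{transfer} applies. Put $A^*=-A$ at the corners at $\infty$, and $A^*=A$ elsewhere. Then $A^*$ has sum $\pi$ in every triangle and sum $2\pi$ at every finite vertex.

To each crossing of an edge attach a vector. It is $u$ if the edge is finite, $(e^{\tau\pi/2},0)$ if its left end is $\infty$, and $(0,1)$ if its right end is $\infty$. I claim that \eqref{sub} holds with $A^*$ in place of $A$, with the entry vector on the left side and the exit vector on the right side. Only triangles at $\infty$ need checking, and each case is read off from \eqref{transfer}.
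\begin{itemize}
\item If the pivot is $\infty$, then $x_1=x_2=1$, and there is equality.
\item If the arc enters by the finite side, there is equality in one coordinate. The other coordinate of the exit vector is zero.
\item If the arc leaves by the finite side, then $x_1=x_3=1$ and $\varphi_2=\pi/2$, and there is equality.
\end{itemize}
Lemma \ref{gb}, applied to $A^*$, finishes the proof as before.
\end{proof}

\subsection{Degeneration}

\begin{lemma}\label{degen}
Suppose that no subsequence of $P_n\in\cP$ converges modulo $\Gamma$. Then, along a subsequence, there are essential subsurfaces $Y_n$ with normal boundary such that
\[
\ell_{\g_0(P_n)}(\partial Y_n)\to0,\qquad \theta(\partial Y_n)-\kappa(Y_n)\to0.
\]
\end{lemma}

\begin{proof}
\emph{Case} (S). The vertex sets leave every compact subset of moduli space. So after M\"obius transformations they lie in $\{|z|\le\delta_n\}\cup\{|z|\ge1/\delta_n\}$, with at least two vertices in each part and $\delta_n\to0$. Cut $P_n$ by the plane spanning the unit circle, and let $Y_n$ be one half of $\partial P_n$. The section is a convex polygon, possibly a doubled segment, with at most $3N$ vertices and diameter $O(\delta_n)$. Its perimeter tends to $0$, and the sum of its exterior angles tends to $2\pi$. The edges meeting the plane do so at angles tending to $\pi/2$. Hence their $\theta_e$ differ from these exterior angles by $o(1)$. Finally, $\kappa(Y_n)=2\pi$.

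\emph{Cases} (E) \emph{and} (H). Using $\Gamma$ and a subsequence, assume that all $P_n$ lie in one $\cP_T$. Let $X_n=\max_ex_e$, scaled to be $1$ in case (E). We may assume that every $x_e/X_n$ converges, and that $X_n$ converges in $(0,\infty]$. The limit of $X_n$ is not $0$ in case (H), because the area is fixed. Call $e$ \emph{short} if $x_e/X_n\to0$, and \emph{long} otherwise. Some edge is short, since otherwise $s$ converges, and then so does $P_n$ by Theorem \ref{known}. By the triangle inequality, each triangle has $0$, $1$ or $3$ short sides.

Let $Y$ be a regular neighborhood of the union of the closed short edges and the triangles with three short sides. Its boundary is nonempty and normal, and crosses only long edges. Keep $Y$ on the right. The arcs with left pivots are exactly those that run along a short side, and every component of $\partial Y$ has such an arc.

Put $\tau=0$ in \eqref{transfer}. Then each $Q_l$ tends to the identity, and each $Q_r$ tends to a lower triangular matrix. The product around a component of $\partial Y$ has determinant $1$, and its limit is lower triangular with upper left entry $1$. So its trace tends to $2$, and $\ell_{\g_0(P_n)}(\partial Y)\to0$.

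Suppose $X_n$ is bounded. Then the angles $A$ at left pivots tend to $0$, and so do the angle defects $\Delta_f$ of the triangles with a short side. A peripheral component of $\partial Y$ would have only left pivots, with angle sum $\Theta_v$. This is impossible, so $Y$ is essential. By \eqref{phi} and Lemma \ref{gb},
\[
\theta(\partial Y)=\sum_{\rm right}A+\sum_{\rm left}A=\kappa(Y)+o(1).
\]

Suppose $X_n\to\infty$. By \eqref{trig}, $\theta_e\to0$ on all long edges. So each component $\gamma$ of $\partial Y$ has $\theta(\gamma)\to0$, and is therefore not peripheral. Replace $Y$ by an annular neighborhood of $\gamma$, for which $\kappa=0$.
\end{proof}

\begin{theorem}\label{proper}
The preimage under $F$ of a compact set $K\subset\Omega$ is compact.
\end{theorem}

\begin{proof}
Let $F(P_n,\tau_n)\in K$. Then $\tau_n$ is bounded, and $\mu(F(P_n,\tau_n))$ has a positive lower bound. Lemma \ref{lengths} gives
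\[
\ell_{\g_\tau(P)}(\partial Y)-\tau\kappa(Y)\le\ell_{\g_0(P)}(\partial Y)+\tau\bigl(\theta(\partial Y)-\kappa(Y)\bigr).
\]
So the conclusion of Lemma \ref{degen} fails. Hence, along a subsequence, $\tau_n$ and $\psi_nP_n$ converge for some $\psi_n\in\Gamma$. Then $\psi_nF(P_n,\tau_n)$ converges too. By (T3), the $\psi_n$ take finitely many values, so a subsequence of $P_n$ converges.
\end{proof}

\subsection{Monotonicity}

The following lemma expresses the concavity of volume found by Rivin \cite{R2} and Leibon \cite{Le}. I include a proof to cover the degenerate cases.

\begin{lemma}\label{mono}
If $P,P'\in\cP_T$, then $\langle\theta'-\theta,\ \log x'-\log x\rangle\le0$, with equality only if $\theta'=\theta$.
\end{lemma}

\begin{proof}
For $n\ge3$ positive angles with sum $\pi$, the form
\[
q(\beta_1,\dots,\beta_n)=\sum\cot\beta_j\,d\beta_j^2
\]
is positive definite on $\sum d\beta_j=0$. For $n=3$, eliminating one variable leaves a matrix with positive diagonal and determinant $1$. That case shows that merging two angles does not increase $q$, and the general case follows by induction.

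In cases (E) and (H) put $\alpha_k=\pi/2-\varphi_k$. By \eqref{phi}, it suffices to show for each triangle that
\begin{equation}\label{tri}
\sum_k(\alpha_k'-\alpha_k)(\log x_k'-\log x_k)>0\qquad\text{unless }\alpha'=\alpha.
\end{equation}
Interpolate the angles linearly. The sum is then the integral of the form $\sum d\alpha_k\,d\log x_k$ along the segment. In case (E) this form is $q(\alpha_1,\alpha_2,\alpha_3)$, by the law of sines. In case (H) put $\delta=\sum\alpha_k-\pi$, which is half the area. For $\{j,k,l\}=\{1,2,3\}$ we have
\[
A_k+\alpha_j+\alpha_l=\pi,\qquad x_k^2=\frac{\sin\delta\,\sin\alpha_k}{\sin A_j\sin A_l}.
\]
Differentiating gives the positive definite expression
\[
4\sum_kd\alpha_k\,d\log x_k=q(A_1,A_2,A_3,\delta,\delta)+\sum_kq(A_k,\alpha_j,\alpha_l).
\]

In case (S) the inner product does not depend on the chart, since $\theta'-\theta\in W$. Send the same vertex of both polyhedra to $\infty$. By \eqref{cross}, a finite edge has $\theta_e\equiv\pi-\alpha-\tilde\alpha$ modulo $2\pi$. Here $\alpha,\tilde\alpha$ are the opposite Euclidean angles, taken to be $0$ at $\infty$. The two sides could differ only if $\theta_e=\alpha=\tilde\alpha=\pi$. Then $e$ would be a side of a doubly covered polygon with a vertex between its ends, which is absurd.

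So it again suffices to prove \eqref{tri}, now allowing triangles with angles $\pi,0,0$ and nonzero sides. If just one of the two triangles is degenerate, use approximation and Fatou's lemma in the integral above. If $\alpha=(\pi,0,0)$ and $\alpha'=(0,\pi,0)$, the sum is $\pi\log(x_1x_2'/x_2x_1')>0$. Equality in the lemma thus forces $\theta_e'=\theta_e$ on every finite edge. The vertex sent to $\infty$ was arbitrary, so $\theta'=\theta$.
\end{proof}

\section{Ideal polyhedra are determined by their sheared metric}

\begin{theorem}\label{cell}
For every $\tau\ge0$, the map $\g_\tau$ is injective on each $\cP_T$.
\end{theorem}

\begin{proof}
By Theorem \ref{known} we may assume $\tau>0$. Suppose $\g_\tau(P)=\g_\tau(P')$, so that $s+\tau\theta=s'+\tau\theta'$ by (T1). With $y=\log x'-\log x$, antisymmetry gives
\[
\tau\langle\theta'-\theta,y\rangle=-\langle\eps y,y\rangle=0.
\]
By Lemma \ref{mono}, $\theta'=\theta$. Hence $s'=s$, and $P'=P$ by Theorem \ref{known}.
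\end{proof}

\begin{proof}[Proof of Theorem \ref{principle}]
Orient the target so that $f_0$ has degree $1$. By (2) the fibers of $f_t$ are discrete, so the local degree $\deg(f_t,p)$ is defined at every $p$. Let $U$ be the union of the interiors of the covering sets. It is open and dense. For $p\in U$, all the $f_t$ are injective on one ball about $p$. So $\deg(f_t,p)$ does not depend on $t$, and equals $1$.

The complement of $U$ is a countable union of nowhere dense compact sets on which $f_t$ is injective. Their images are nowhere dense, by invariance of domain applied to the inverse maps. So $f_t(\R^m\setminus U)$ is meager.

Given any $p$, choose a closed ball $B$ about $p$ containing no other point of its fiber. Since $f_t$ is open on $U$, there are points $p'$ arbitrarily near $p$ whose whole fiber lies in $U$. For such a $p'$ close enough to $p$,
\[
\deg(f_t,p)=\#\bigl(B\cap f_t^{-1}(f_t(p'))\bigr)\ge1.
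\]
In particular $f_t$ is open.

By (4) and homotopy invariance, the sum of the local degrees over the fiber of a point of $\Omega$ is locally constant. By (1) and (3) it equals $1$. Each term is at least $1$, so the fiber is a single point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a),(b)]
Theorems \ref{known}, \ref{cell}, \ref{omega} and \ref{proper} give the four conditions of Theorem \ref{principle}. This proves (a), and shows that $\g_\tau$ is open. In the cases of (b), we have $\ell(\partial Y)\ge\tau\kappa(Y)$ on the open set $\g_\tau(\cP)$, by Theorem \ref{necessary}. Fenchel--Nielsen coordinates show that $\ell(\partial Y)$ has no local minimum on $\cT(\tau\Theta)$. So the inequality is strict, and $\g_\tau$ is a continuous open bijection onto the admissible set.
\end{proof}

Theorems \ref{char} and \ref{uniq} are case (S) of part (b), with the markings forgotten.

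\begin{proof}[Proof of Corollary \ref{volume}]
The set is homeomorphic to $\cP\cong\R^m$. For the volume, work near a polyhedron whose vertices are finite, with no four concyclic. There $d(s+i\theta)=\eps y$, where $y_{ab}=d\log(a-b)$. Extend $\omega$ complex bilinearly. By (T4), its pullback under $s+i\theta$ is a constant multiple of
\[
\sum_{\text{faces }abc}d\log\frac{a-b}{c-a}\wedge d\log\frac{b-c}{c-a}.
\]
Every term vanishes, because the two ratios add up to $-1$. (Compare the computations of Charbonnier, David and Eynard \cite{CDE}.) Taking real and imaginary parts, we find for any two variations that
\[
\omega(\dot s_1,\dot s_2)=\omega(\dot\theta_1,\dot\theta_2),\qquad
\omega(\dot s_1,\dot\theta_2)+\omega(\dot\theta_1,\dot s_2)=0.
\]
Hence $\g_\tau^*\omega=(1+\tau^2)\,\g_0^*\omega$. The excluded polyhedra form a null set. Its images are null too, since $s$ and $\theta$ locally extend smoothly beyond $\cP_T$. So the $\Gamma$-equivariant homeomorphism $\g_\tau\g_0^{-1}$ multiplies volume by $(1+\tau^2)^{N-3}$.
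\end{proof}

\section{Complex shears and parallel surfaces}

Let $\im\tau>0$ and $P\in\cP_T$. Cut the uncompleted surface $M=M_T(s+\theta\re\tau)$ along its edges, and insert flat strips $\R\times[0,\theta_e\im\tau]$. The result is a Riemann surface $G=\g_\tau(P)$, with a conformal length element $\rho$ of class $C^{1,1}$. Its curvature is $-1$ on the triangles and $0$ on the strips. Collapsing the strips is a $1$-Lipschitz map $G\to M$. It takes each \emph{leaf} $\R\times\{\text{point}\}$ isometrically to an edge.

The coordinates $\zeta^\pm$ of an edge place its triangles in the lower half-plane. They continue holomorphically across the strip, which they map to a sector, and they satisfy $\zeta^+=e^{s_e+\tau\theta_e}\zeta^-$.

For $\tau=i$ this is Thurston's decomposition of the complement of $V$ into ideal polygons and lunes \cite{KP}. So $\g_i$ is the second homeomorphism of Theorem \ref{known}. There is a map $\g_i(P)\to\g_\tau(P)$ which is the identity on the triangles and is $\xi+i\eta\mapsto\xi+\tau\eta$ on the strips, in the coordinate $\log\zeta^-$ suitably translated. Its Beltrami coefficient has modulus at most $|\tau-i|/|\tau+i|<1$.

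This has three consequences. First, the ends of $G$ are punctures. Second, $\g_\tau(P)$ is at bounded Teichm\"uller distance from $\g_i(P)$, uniformly in $P$ and locally uniformly in $\tau$. Third, $\g_\tau(P)$ is continuous in $(P,\tau)$. Indeed, the lunes move continuously with $P\in\cP_T$, and uniformly quasiconformal maps depend continuously on their Beltrami coefficients under convergence almost everywhere.

\begin{lemma}\label{ends}
Let $t$ be a holomorphic coordinate centered at a puncture $v$ of $G$. On the universal cover of this end, let $B$ be the pullback of a Busemann function of $M$, increasing towards $v$. Put $k=i\tau\Theta_v/2\pi$. Then, for some $\delta>0$,
\[
\rho=\bigl(1+O(|t|^\delta)\bigr)\Bigl|k\frac{dt}{t}\Bigr|,\qquad
B=\re(k\log t)+\mathrm{const}+O(|t|^\delta).
\]
\end{lemma}

\begin{proof}
It suffices to find one such coordinate. The coordinates $\zeta^\pm$ that put $v$ at $\infty$ differ by affine maps. So one of them continues to a function $\zeta$ on the cover of the end. On a triangle, $\rho=|d\zeta^\pm|/|\im\zeta^\pm|$, and $e^B$ is proportional to $|\im\zeta^\pm|$. On a strip, $\rho=|d\zeta^\pm|/|\zeta^\pm|$, and $e^B$ is proportional to $|\zeta^\pm|$. By continuity we can normalize $B$ so that $\rho=e^{-B}|d\zeta|$ throughout. On any fixed finite union of these pieces, $e^B=|\zeta|+O(1)$ and $\arg\zeta$ is bounded near $v$.

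A generator $h$ of the deck group satisfies $\zeta\circ h=e^{\tau\Theta_v}\zeta+\beta$ for a constant $\beta$, and $\log\zeta\circ h-\log\zeta\to\tau\Theta_v$ on such a union. If $e^{\tau\Theta_v}\ne1$, put $w=\log(\zeta-\zeta_0)$, where $\zeta_0$ is the fixed point of this affine map. Otherwise let $w$ be the solution near $\log\zeta$ of
\[
\zeta=e^w+\frac{\beta w}{\tau\Theta_v}.
\]
In both cases $w$ is holomorphic for large $|\zeta|$, and
\[
w\circ h=w+\tau\Theta_v,\qquad w=\log\zeta+O(|\zeta|^{-1/2}),\qquad
dw=\bigl(1+O(|\zeta|^{-1})\bigr)\frac{d\zeta}{\zeta}.
\]
So $t=e^{w/k}$ is single-valued near $v$, and winds once around $0$. Since $\im\tau>0$, its modulus on a fundamental domain is comparable to a negative power of $|\zeta|$. Hence $t$ is a coordinate at $v$, and the estimates hold on a fundamental domain. They hold everywhere because $\rho/|dw|$ and $B-\re w$ are invariant under $h$.
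\end{proof}

For grafting on closed surfaces, Scannell and Wolf \cite{SW} and Dumas and Wolf \cite{DW} prove injectivity by studying the linearized curvature equation of the grafted metric. The next proof uses the nonlinear equation.

\begin{theorem}\label{cellc}
If $\im\tau>0$, then $\g_\tau$ is injective on each $\cP_T$.
\end{theorem}

\begin{proof}
Suppose $P,P'\in\cP_T$ have the same image. Identify $G$ with $G'$ conformally, respecting the markings, and write $\rho'=e^u\rho$. By Lemma \ref{ends}, $u=O(|t|^\delta)$ at the punctures, so all the integrals below converge.

At each lift of a puncture, choose $B$ arbitrarily, and then choose $B'$ so that $B'-B\to0$. Lemma \ref{ends} allows this. For a lifted edge $e$, let $\lambda_e$ and $\lambda_e'$ be the signed distances between the horocycles $B=0$ at its ends, and between the horocycles $B'=0$. The difference $y_e=(\lambda'_e-\lambda_e)/2$ does not depend on the choice of $B$, so it defines a vector $y\in\R^E$. It satisfies
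\begin{equation}\label{shears}
\eps y=s'-s+(\theta'-\theta)\re\tau.
\end{equation}

Take a leaf of $G$ over $e$, or the edge itself if $\theta_e=0$. A long segment of it, from $p$ to $q$, has $\rho$-length $\lambda_e+B(p)+B(q)$, where each $B$ belongs to the nearby end. Collapse the segment to $M'$ and develop it into the hyperbolic plane. This shows that its $\rho'$-length is at least $\lambda'_e+B'(p)+B'(q)$, the distance between the horocycles through its ends. Hence
\begin{equation}\label{leaf}
\int_{\rm leaf}(e^u-1)\,\rho\ \ge\ 2y_e.
\end{equation}
Let $\chi$ and $\chi'$ be the indicator functions of the unions of the triangles of $G$ and of $G'$. Integrate \eqref{leaf} over the strips, and add the same inequality with $P$ and $P'$ exchanged. With $dA$ the area element of $\rho$, we get
\[
2\im\tau\,\langle\theta-\theta',y\rangle\le
\int\Bigl[(1-\chi)(e^u-1)+(1-\chi')(e^{-u}-1)e^{2u}\Bigr]dA.
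\]
The curvature equation reads $\Delta_\rho u=\chi'e^{2u}-\chi$. Since $e^{\pm u}-1\ge\pm u$, the integrand is at most $-(e^u-1)^2+u\Delta_\rho u$. For $\eta>0$, the function $u_\eta=\operatorname{sign}(u)\max(|u|-\eta,0)$ has compact support, so
\[
\int u_\eta\,\Delta_\rho u\,dA=-\int_{|u|>\eta}|\nabla u|^2dA\le0.
\]
Letting $\eta\to0$, we obtain
\begin{equation}\label{anti}
2\im\tau\,\langle\theta'-\theta,y\rangle\ \ge\ \int(e^u-1)^2dA.
\end{equation}

Put $y^0=\log x'-\log x$. By (T2), $\theta'-\theta=\eps\nu$ for some $\nu$. Then \eqref{shears} says that $\eps(y-y^0)=(\re\tau)\,\eps\nu$, and therefore
\[
\langle\theta'-\theta,y-y^0\rangle=-\langle\nu,\eps(y-y^0)\rangle=0.
\]
So the left side of \eqref{anti} is at most $0$ by Lemma \ref{mono}. It follows that $u=0$ and $\theta'=\theta$. Now \eqref{leaf} gives $y\le0$, and by symmetry $y=0$. By \eqref{shears}, $s'=s$, and so $P'=P$.
\end{proof}

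\begin{proof}[Proof of Theorem \ref{main}(c)]
Apply Theorem \ref{principle} to $f_t=\g_{(1-t)i+t\tau}$, with $I=[0,1]$ and $\Omega=\cT(0)\times I$. Conditions (1) and (2) are Theorems \ref{known} and \ref{cellc}, and (3) is clear. Condition (4) holds because the $f_t$ stay at bounded Teichm\"uller distance from $f_0$, and closed Teichm\"uller balls are compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parallel}]
For $r=0$ this is Rivin's theorem. For $r>0$, the parallel surface consists of the faces of $P$ scaled by $\cosh r$, joined by flat strips of width $\theta_e\sinh r$. Dividing all lengths by $\cosh r$ gives $\g_{i\tanh r}(P)$. Now apply Theorem \ref{main}(c).
\end{proof}

\section{Directions for further research}

I expect \eqref{adm} to be necessary for all hyperbolic cone metrics. The proof of Theorem \ref{necessary} does not extend as it stands, because it needs a Euclidean structure along $\partial Y$. Spherical cone metrics are not treated here, since \eqref{tri} fails for spherical triangles.

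It would also be interesting to know whether a convex cocompact hyperbolic $3$-manifold is determined by the conformal structure of the surface at a given distance $r$ from its convex core. This would join the theorem of Dular and Schlenker \cite{DS}, at $r=0$, to the Ahlfors--Bers theorem, at $r=\infty$.

\end{document}
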